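\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\F{\mathbb F}
\def\wh{\widehat}\def\ov{\overline}
\def\G{\Gamma}\def\La{\Lambda}\def\cG{\mathcal G}
\def\sH{\mathsf H}\def\sV{\mathsf V}
\def\<{\langle}\def\>{\rangle}

\begin{document}
\title{Free-by-cyclic groups are almost profinitely rigid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Only finitely many free-by-cyclic groups, up to isomorphism, can have a given profinite completion. This answers a question of Nyberg-Brodda, who showed that the number can be arbitrarily large. No restriction is placed on the monodromy or the first Betti number. We prove that a profinite isomorphism is discrete on the vertex groups that carry the exponential growth, and we control the remaining vertex groups by a finiteness theorem for marked virtually free groups.
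\end{abstract}
\maketitle

\section{Introduction}

By a free-by-cyclic group we mean a group $F\rtimes\Z$ with $F$ free of finite rank. Nyberg-Brodda \cite{NB} recently showed that arbitrarily many non-isomorphic groups of this form can have the same finite quotients, and he asked whether infinitely many can. We prove that they cannot.

\begin{thmA}\label{A}
For every free-by-cyclic group $G$, there are only finitely many isomorphism classes of free-by-cyclic groups $G'$ with $\wh{G'}\cong\wh G$.
\end{thmA}

The isomorphism of completions is not assumed to respect any fibration. By \cite{NB}, there is no bound independent of $G$. Our proof does not compute a bound, and it says nothing about groups that are not free-by-cyclic.

The first step is to separate exponential from polynomial growth.

\begin{thmA}\label{B}
Every free-by-cyclic group $G$ splits as a finite bipartite graph of finitely generated groups, with vertex groups $V_i$ and $P_j$, where the $P_j$ are free-by-cyclic with polynomially growing monodromy, so that the following holds. If $G'$ is free-by-cyclic and $\Phi:\wh G\to\wh{G'}$ is an isomorphism, then each $\Phi(V_i)$ is conjugate into $G'$. Moreover, $G'$ splits over the same graph, with the same edge groups and the same $V_i$, and with each $P_j$ replaced by a free-by-cyclic group that has the same completion.
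\end{thmA}

The groups $P_j$ are built from free-by-cyclic groups with centre, whose central quotients are virtually free. The gluing leaves markings on these quotients. They are controlled by a refinement of the following result.

\begin{thmA}\label{C}
Let $\La$ be a finitely generated virtually free group, marked with finitely many conjugacy classes of finite tuples of infinite cyclic subgroups. Up to isomorphism, there are only finitely many marked virtually free groups $\La'$ for which some isomorphism $\wh\La\to\wh{\La'}$ matches the conjugacy classes of the tuples of closures.
\end{thmA}

We turn to earlier work. Finiteness theorems like Theorem \ref{A} are known for polycyclic groups \cite{GPS} and for hyperbolic 3-manifold groups \cite{Liu}, and Xu \cite{Xu} has now proved rigidity among the latter. Among free-by-cyclic groups, rigidity was proved by Bridson, Reid and Wilton \cite{BRW} for fibres of rank two, and by Bridson and Piwek \cite{BP} for groups with centre. The closest precedent for Theorem \ref{A} is due to Hughes and Kudlinska \cite{HK}, who proved finiteness for irreducible free-by-cyclic groups with first Betti number one.

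Our proof has two halves. In the first, we follow \cite{Liu,HK} in comparing periodic orbits by means of Reidemeister torsion. We use Ax's theorem to show that $\Phi$ is integral on the homology classes of exponentially growing orbits; compare \cite{Han,Xu}. We then isolate small families of orbits on faces of Newton polytopes, where positivity forces $\Phi$ to be discrete.

The second half has to allow for the fact that $\Phi$ need not be discrete on the $P_j$. It may raise different elements to unrelated powers in $\wh\Z^\times$, as it does in Wilkes's graph manifolds \cite{Wilkes}, and it may twist by amounts in $\wh\Z$. We show that the only constraints on these exponents are linear equations with bounded coefficients. When all the units are sufficiently close to $1$, the equations can be solved in integers, and this yields a discrete isomorphism. Theorem \ref{A} then follows from the pigeonhole principle. The analysis of free groups builds on Wilton's idea of deleting lifts of words in finite covers \cite{W1}, and on the cut sets of Cashen and Macura \cite{CM}.

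Section \ref{s:pre} contains preliminaries. Periodic orbits are compared in Section \ref{s:orb}, and Theorem \ref{B} is deduced in Section \ref{s:red}. Section \ref{s:free} concerns free groups and is independent of the previous two. Theorems \ref{A} and \ref{C} are proved in Section \ref{s:fin}.

\section{Preliminaries}\label{s:pre}

We refer to \cite{Rib} for profinite trees and to \cite{GL} for JSJ decompositions. A bar over a subgroup denotes its closure.

\subsection{Fibred subgroups}

A \emph{fibration} of $G$ is a non-zero homomorphism $\chi:G\to\Z$ whose kernel $F$ is free of finite rank. We call $\chi(g)$ the \emph{degree} of $g$. A subgroup $A$ is \emph{fibred} if $A\cap F$ is finitely generated and $\chi(A)\ne0$. For example, the centraliser $C(g)$ of an element of non-zero degree is fibred.

By M.~Hall's theorem, a fibred subgroup $A$ lies in a finite-index subgroup whose fibre has $A\cap F$ as a free factor. Moreover $A$ is closed and $\ov A=\wh A$. Free-by-cyclic groups are good in Serre's sense, and they are conjugacy separable \cite{DHKT}. The class is closed under passage to finite index, so the centraliser in $\wh G$ of any $g\in G$ is $\ov{C(g)}$ \cite{Min}.

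\begin{lemma}\label{l:sep}
Let $g\in G$ have non-zero degree and let $A,B\le G$ be fibred.
\begin{enumerate}
\item If $h\in G$ and $\ov{\<h\>}$ is conjugate to $\ov{\<g\>}$, then $h$ is conjugate in $G$ to $g^{\pm1}$.
\item If $x\in\wh G$ and $x^{-1}gx\in\ov A$, then $x\in\ov{C(g)}\,G\,\ov A$.
\item If $g\in A\cap B$, then $\ov A\cap\ov B=\ov{A\cap B}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $h$ is conjugate to $g^\lambda$ with $\lambda$ a unit, then comparing degrees gives $\lambda=\pm1$.

(2) We may assume that $A\cap F$ is a free factor, so that the double $D=G*_AG$ is free-by-cyclic. Use subscripts for the two copies of $G$, and let $e=[v_1,v_2]$ be the base edge of the tree of $D$. The element $x_1x_2^{-1}$ conjugates $g_2$ to $g_1$, so it is a limit of elements $d\in D$ that do the same. As $C_D(g_1)$ is finitely generated, the paths $[v_1,dv_2]$ meet only finitely many $C_D(g_1)$-orbits of edges. The limiting path is the edge $x_1e$, so $x_1\in\ov{C_D(g_1)}D\ov A$. Now retract $D$ onto $G$.

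(3) After multiplication by an element of $\ov{\<g\>}$, any element of $\ov A\cap\ov B$ has degree in $\Z$. The claim then follows from two facts about finitely generated subgroups of $F$: their double cosets are closed, and closure commutes with their intersections.
\end{proof}

\subsection{Frames}

Let $\G,\G'$ be groups whose completions have been identified with one group $\cG$. We assume that both are finitely generated and virtually free, or that both are free-by-cyclic with chosen fibrations. A \emph{frame} is a coset $x\G'\in\cG/\G'$, which we often denote by $x$.

A subgroup $H\le\G$ is \emph{integral} if it fixes a frame, that is, if it is conjugate into $\G'$. It is \emph{defined over} $x$ if $\ov H=x\ov{H'}x^{-1}$, where $H'\le\G'$ is finitely generated (in the first case) or fibred (in the second). It is \emph{rational} if it is defined over some frame. An element $g$ of infinite order is rational if $\<g\>$ is; then $g=xg'^{\lambda}x^{-1}$ with $g'\in\G'$ and $\lambda\in\wh\Z^\times$.

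Finite-index subgroups of rational subgroups are rational. Conversely, suppose that $H_1\lhd H$ has finite index and that the frames defining $H_1$ form one $\ov{H_1}$-orbit. Then $\ov H$ is the product of $\ov{H_1}$ and the stabiliser of such a frame, so $H$ is rational.

Let $g$ be rational. Lemma \ref{l:sep} has the following consequences, which hold for virtually free groups by Lemma \ref{l:rat}.
\begin{itemize}
\item The frames defining $g$ also define $C(g)$, and they form one orbit under any open subgroup of $\ov{C(g)}$.
\item If $g\in A$, then every $\ov A$-orbit of frames defining $A$ contains a frame defining $g$.
\end{itemize}
Roots of $g$ are also rational. Indeed $C(g')/\<g'\>$ is virtually free, so every finite subgroup of its completion is conjugate to a discrete one.

\begin{lemma}\label{l:glue}
Let $A\le\G$ act cocompactly on a tree $T$, where $A$ and all stabilisers are finitely generated (respectively, fibred). Suppose that each vertex $v$ is equivariantly assigned an $\ov{A_v}$-orbit $O_v$ of frames defining $A_v$. Suppose that for each edge $e=[v,w]$, some frame in $O_v\cap O_w$ defines $A_e$.

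Then $A$ is defined over these frames. The group $A'$ splits over the same graph, with local groups $A_v'$ and $A_e'$, and its tree $T'$ has the same completion $\wh T$ as $T$.

The condition on $e$ holds if $A_e$ contains a rational element whose centraliser in $\G$ is virtually contained in $A_v$ or $A_w$.
\end{lemma}

\begin{proof}
The common frames give embeddings $A_e'\to A_v'$ and a homomorphism from the fundamental group $A'$ of the resulting graph of groups to $\G'$. The local groups are closed in $\G'$ and inherit their full profinite topologies, so this splitting is efficient. Its completion differs from that of the splitting of $A$ only by conjugations in the vertex groups. Hence $\wh{A'}\to\cG$ is an isomorphism onto a conjugate of $\ov A$, and $A'\to\G'$ is injective. In the free-by-cyclic case, the fibre of $A'$ is a finite graph of finitely generated groups, so $A'$ is fibred.

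For the last assertion, the two observations above give a frame in $O_v\cap O_w$ that defines the element. It defines $\ov{A_e}=\ov{A_v}\cap\ov{A_w}$ by Lemma \ref{l:sep}(3) or Lemma \ref{l:rat}.
\end{proof}

\subsection{Train tracks}

A power of the monodromy of $G$ has a completely split train track representative $f:X\to X$ \cite{FH2}. Let $\Sigma$ be the directed graph with a vertex for each cell of $X$, and an arrow for each occurrence of a cell in the image of a cell of the same dimension. It maps to the mapping torus, and all arrows have the same positive degree. Paths in $\Sigma$ are always directed. We write $\Sigma_N$ for the cover corresponding to a finite-index subgroup $N$.

Each exponentially growing stratum gives a strongly connected component $\Sigma_r$, and we let $H_r\le G$ be the image of $\pi_1\Sigma_r$. There are finitely many primitive closed paths outside the $\Sigma_r$; call them \emph{exceptional}. Every closed path determines a periodic orbit and a conjugacy class. The \emph{index} of a conjugacy class of positive degree is that of the corresponding fixed point class of a power of $f$. We use the following facts from \cite[\S\S3--4]{FH2}.
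\begin{itemize}
\item[(T1)] All but finitely many primitive closed paths give orbits in the interiors of exponentially growing edges. These \emph{interior} paths and their powers have index $\pm1$, and are conjugate to no other closed path.
\item[(T2)] Each periodic vertex is principal, or has a power of its orbit represented in some $\Sigma_r$.
\item[(T3)] An edge $E$ in a non-exponential irreducible stratum satisfies $f(E)=Eu$ with $u$ lower. Its initial vertex is principal. If $E$ grows faster than linearly, then no Nielsen path crosses it.
\end{itemize}
For a principal automorphism, the rank of the fixed subgroup plus the number of its orbits of attracting ends is at least $2$. The index is at most $1$ minus this sum \cite{ZZ}. So principal orbits and their powers have negative index.

\subsection{Dehn fillings}\label{ss:fill}

The group $G$ is hyperbolic relative to the mapping tori $P$ of the maximal polynomially growing subgroups of $F$ \cite{DL}. Killing deep characteristic finite-index subgroups of the groups $P\cap F$ gives a hyperbolic group $G^\flat=F^\flat\rtimes\Z$ \cite{Os}.

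For all sufficiently deep choices, $F^\flat$ is hyperbolic and virtually special, by the Malnormal Special Quotient Theorem \cite{Wise}. Then $G^\flat$ is cubulated \cite{DKM}, hence virtually special \cite{Agol}. This use of fillings comes from \cite{DHKT}. We may enlarge the peripheral structure by loxodromic subgroups, and a second application of \cite{Wise} then fills any chosen peripheral subgroups to finite groups. Every finite quotient of $G$ factors through a virtually special filling of each of these kinds.

\section{Periodic orbits}\label{s:orb}

Fix free-by-cyclic groups $G,G'$ with the same completion $\cG$, and a fibration $\chi$ of $G$. Finite-index subgroups $N\le G$ correspond to $N'=\ov N\cap G'$.

\begin{proposition}\label{p:orb}
There is a fibration $\chi'$ of $G'$ that agrees with $\chi$ on integral elements and has the following properties.
\begin{enumerate}
\item Every element all of whose positive powers have non-zero index is rational.
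\item Every $H_r$ is integral.
\end{enumerate}
\end{proposition}

\subsection{Isolating orbits on a face}

The leaves of the lamination of a stratum are carried by $H_r\cap F$, so $H_r$ is neither cyclic nor parabolic. It is therefore generated by finitely many loxodromic closed paths at a base vertex, no two of which have conjugate powers. One of them may be prescribed.

Given a normal subgroup $N_0$ of finite index, let $y_0,\dots,y_k\in N_0$ be high powers of these generators, all of the same degree. By the usual ping-pong argument, they freely generate a subgroup $L$ that is quasi-isometrically embedded in the relative Cayley graph. Moreover, for $g\notin L$, the group $L\cap gLg^{-1}$ is conjugate in $L$ into some $\<y_j\>$.

\begin{lemma}\label{l:face}
Fix a large $s$. Let $h_i=y_0^sw_iy_0^s$ for $i=1,2,3$, where the $w_i$ are independent random positive words of length $\ell$ in the $y_j$. With probability tending to $1$ as $\ell\to\infty$, the group $H=\<h_1,h_2,h_3\>$ is free of rank $3$ and malnormal in $G$, and there exist a finite-index subgroup $N$, with $H\le N\le N_0$, and a class $\eta\in H^1(N;\Z)$ such that:
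\begin{enumerate}
\item the $h_i$ are independent in $H_1(N;\Q)$;
\item $\eta\le0$ on all closed paths in $\Sigma_N$, with equality exactly for the positive words in the $h_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
The cusped spaces of deep fillings are uniformly hyperbolic and locally isometric to that of $G$ \cite{AGM}. So $L$ embeds in them with uniform quasi-isometry constants and at bounded depth. Paths in $\Sigma$ are uniform quasi-geodesics for the word metric of every filling, since the degree increases linearly along them. By the proof of the Morse lemma, a periodic path at finite distance from a line of $L$ lies within a word distance $D$ of it that is independent of the filling. Fix a filling $G^\flat$ whose kernel lies in $N_0$ and which is injective on a ball much larger than $D$. Then every conjugacy in $G^\flat$ between a closed path and an element of $L$ lifts to $G$.

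In a cubulation of $G^\flat$, choose a hyperplane $\mathcal W$ that separates the ends of the axis of $y_0$, and take $s$ large relative to these choices. Generically $H$ is malnormal in $L$ and meets no conjugate of any $\<y_j\>$, so it is malnormal in $G$. Its Stallings graph consists of a trunk containing $y_0^{2s}$, which branches into three long arcs that then rejoin. The tree of $H$ comes near $\mathcal W$ only in the middle of one trunk.

For a deep finite-index subgroup $W_0$ of the stabiliser of $\mathcal W$, the group $M=\<H,W_0\>$ is the free product $H*W_0$. Its reduced words give uniform quasi-geodesics, and the $M$-translates of $\mathcal W$ are disjoint. Quasiconvex subgroups are separable \cite{HW}. So for any $R$, there is a finite-index subgroup $N^\flat\ge M$ such that every $N^\flat$-translate of $\mathcal W$ within distance $R$ of $\mathcal W$ is an $M$-translate. Let $N$ be its preimage. By virtual retractions \cite{HW} and transfer, we may assume (1) and $N\le N_0$.

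Let $\xi\in H^1(N;\Z)$ be dual to $\mathcal W$, let $m=\chi(h_i)$, and put $\eta=m\xi-\chi$. This vanishes on $H$. Divide the hyperplane crossings of a periodic path into maximal runs that belong to one translate of $M\mathcal W$. Along a run, the path fellow-travels a reduced word of $H*W_0$. The $H$-syllables contribute $0$ to $\eta$. The $W_0$-syllables are long, so they have positive degree and contribute negatively. Thus a run contributes at most a constant independent of $R$, whereas a gap between runs has length at least $R$ and no crossings.

For large $R$, it follows that $\eta<0$ unless the path is conjugate into $H$. In that case it traverses each long arc forwards, so it is conjugate to a positive word. By (T1), it equals that word.
\end{proof}

\subsection{Torsion and integrality}

Let $\sH_N$ and $\sH_N'$ be the free abelianisations of $N$ and $N'$. They have the same completion $\wh\sH_N$, and $\sV_N=\sH_N\cap\sH_N'$ is a direct summand of both. The Reidemeister torsion of $N$ is
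\[
\zeta_N=\det(1-A_1)/\det(1-A_0)\in\Q(\sH_N),
\]
where $A_i$ is the signed adjacency matrix of the part of $\Sigma_N$ coming from $i$-cells. Up to a unit of $\Z[\sH_N]$, it does not depend on the fibration. Define $\zeta_N'$ likewise.

The tori $\mathbb T$ and $\mathbb T'$ dual to $\sH_N$ and $\sH_N'$ have the same $\ov\Z_p$-points, namely the continuous characters $z$ of $\wh\sH_N$. Each such $z$ gives a map $h\mapsto z(h)e^{u(h)}$ from $\Z_p[[\wh\sH_N]]$ to a power series ring $\ov\Q_p[[u]]$. By goodness, the chain complexes of $N$ and $N'$ become homotopy equivalent over $\Z_p[[\wh\sH_N]]$. Hence
\begin{equation}\label{e:unit}
\zeta_N/\zeta_N'\ \text{ is a unit in the power series ring at every } z.
\end{equation}

\begin{lemma}\label{l:int}
The class of every closed path in $\Sigma_N$ that lies over some $\Sigma_r$ belongs to $\sV_N$. The same holds for every fibration of $G'$.
\end{lemma}

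\begin{proof}
Let $q\in\ov\Q[\sH_N]$ be an irreducible factor of $\zeta_N$ whose Newton polytope has dimension at least $2$. We first show that each difference $h$ of elements of its support lies in $\sV_N$.

Let $Z=\{q=0\}$ and $d=\dim\mathbb T$. Take a large prime $p$ and a smooth $\ov\Z_p$-point $z$ of $Z$. Parametrise the germ of $Z$ as $ze^u$. Let $Y$ be its Zariski closure in $\mathbb T\times\mathbb T'$, and let $S$ be the smallest subtorus with a coset containing $Y$. Ax's theorem \cite{Ax} says that the transcendence degree of $(u,e^u)$ is at least the $\Q$-linear rank of the coordinates of $u$ plus the number of parameters. Thus
\[
d+\dim Y\ \ge\ \operatorname{tr.deg}(u,e^u)\ \ge\ \dim S+d-1 .
\]
Now $S\to\mathbb T$ is onto while $Y$ maps into $Z$. So $Y$ is a hypersurface in its coset, and the germ $u$ lies in no linear hyperplane. Hence $S\to\mathbb T'$ is also onto.

By \eqref{e:unit}, $Y$ maps into a component $Z'$ of the divisor of $\zeta_N'$. Therefore $Y$ is invariant under the identity components of the kernels of both projections. It follows that $kh=h'$ in $\wh\sH_N\otimes\Z_p$, for some $k>0$ and $h'\in\sH_N'$.

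It also follows that, in the common quotient of $\mathbb T$ and $\mathbb T'$ determined by $S$, the images of $Z$ and $Z'$ differ by translation by the ratio of the two images of $z$. The torus $S$ does not depend on $z$, there are finitely many choices for $Z'$, and $kh$ has finite image on the stabiliser of $Z$. So if $\delta=kh-h'\in\wh\sH_N$, then $z(\delta)$ takes finitely many values as $z$ varies. Since $\delta$ has no $p$-component, $z(\delta)$ depends only on $z$ modulo $p$. The smooth points of $Z(\ov\F_p)$ boundedly generate the divisible group $\mathbb T(\ov\F_p)$, so $\delta=0$. Thus $h\in\sV_N$.

For $N$ as in Lemma \ref{l:face}, the $\eta$-leading part of $\zeta_N$ is $1\pm h_1\pm h_2\pm h_3$. Hence $h_i\in\sV_N$, and so $h_i\in\sV_{N_0}$. The generic words span $H_1(L;\Q)$. So every loxodromic closed path over $\Sigma_r$ has its class in $\sV_{N_0}$, and these classes span the others. The statement for $G'$ follows by symmetry.
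\end{proof}

Thus $\zeta_N$ is the product of an element of $\Q(\sV_N)$ and factors $(1-a)^{\pm1}$, where each $a\notin\sV_N$ is a lift of an exceptional path. The same holds for $\zeta_N'$. By \eqref{e:unit}, every irreducible element of $\ov\Q[\sV_N]$ has the same multiplicity in both. So \emph{the two factors in $\Q(\sV_N)$ agree up to a signed monomial}.

\subsection{A compatible fibration}

Start with any fibration of $G'$. Choose a non-zero $\chi':G'\to\Z$ that agrees with $\chi$ on $\sV_G$, and is non-zero on the exceptional paths of $G'$ whose classes lie outside $\sV_G$.

We claim that \emph{the $\chi'$-leading and $\chi'$-trailing parts of every $\zeta_N'$ are signed monomials}. For the factor in $\Q(\sV_N)$, this holds because $\chi$ is a fibration. Any other irreducible factor comes from an exceptional path $a'$. By \eqref{e:unit}, its class is parallel over $\Q_p$ to that of an exceptional path of $G$. So $\chi(a')\neq0$ in $\wh\Z$, and hence $\chi'(a')\ne0$ whether or not $a'\in\sV_G$.

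The next argument adapts the use of RFRS towers by Friedl and Vidussi, Jaikin-Zapirain, and Kielak; see \cite{Kie}.

\begin{lemma}\label{l:fib}
$\chi'$ is a fibration.
\end{lemma}

\begin{proof}
Let $K=\ker\chi'$ and write $G'=K\rtimes\<t\>$. Take the Fox matrix of the standard presentation of $G'$, and delete the column of a generator of non-zero degree, to obtain a square matrix $J$. By the claim, for each finite quotient $Q$ the determinant of $J$ over $\Z[Q][t^{\pm1}]$ has extreme coefficients $\pm1$. Therefore every finite-index subgroup of $K$ that we meet below has free abelian first homology of finite rank.

Put $K_0=K$ and $K_{j+1}=\ker(K_j\to H_1(K_j;\Z/j!))$. Then $\bigcap K_j=1$, as $G'$ is residually (finite soluble). Each group $B_j=K/[K_j,K_j]$ is virtually abelian. It is torsion-free, because the groups between $K_j$ and $K$ have torsion-free homology.

By L\"uck approximation \cite{JL}, the Linnell division ring $\mathcal D_K$ embeds in an ultraproduct of the Ore fields of the rings $\Q B_j$. Call $Y\in\mathcal D_K$ \emph{polynomial} if almost all of its coordinates lie in $\Q B_j$. Since $G'$ is $\ell^2$-acyclic, $J$ is invertible over the skew Laurent series ring $\mathcal D_K((t))$.

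\emph{Step 1: the coefficients of $J^{-1}$ are polynomial.} Fix $j$ and put $\sH=H_1(K_j)$. By the Ore condition, there is a non-zero skew polynomial $q$ over $\Z\sH$ such that $qJ^{-1}$ has entries in $\Z[B_j\rtimes\Z]$. Call a torsion character $\omega$ of $\sH$ \emph{good} if the lowest coefficient of $q$ does not vanish on its $G'$-orbit. Each coefficient of $J^{-1}$ is a combination of coset representatives of $\sH$, with coefficients $a/b$ in $\Q(\sH)$. These can be evaluated at a good $\omega$, giving the inverse of $J$ in a finite quotient. The values are therefore algebraic integers.

Suppose that $a,b$ are coprime and $b$ is not a monomial. Choose a large prime $p$ such that $t$ is triangular on $\sH\otimes\Z_p$. Choose $\omega_0$, of order prime to $p$, with $b(\omega_0)\equiv0\not\equiv a(\omega_0)$ modulo a prime over $p$.

By Laurent's theorem \cite{Lau}, there are finitely many non-zero $h_i\in\sH$ such that $\omega$ is good whenever $\omega(t^kh_i)\neq1$ for all $i,k$. Take a functional on $\sH\otimes\Z_p$ whose values on the triangular basis have rapidly decreasing valuations. Its valuation on $t^kh_i$ is finite and independent of $k$. It therefore yields a character $\omega_1$ of $p$-power order such that $\omega_0\omega_1$ is good. But $a/b$ is not integral at $\omega_0\omega_1$, a contradiction.

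\emph{Step 2: polynomial elements lie in $\Q K$.} We use induction on Hughes's complexity, in the following form; see \cite{DHS} and \cite[\S4]{JL}. After multiplication by an element of $K$, each $Y\in\mathcal D_K$ lies in $\mathcal D_H$ for a finitely generated $H\le K$ such that, for every epimorphism $H\to\Z$, the Laurent coefficients of $Y$ have smaller complexity than $Y$.

If $H=1$, then $Y\in\Q$. Otherwise take the largest $i$ with $H\le K_i$, and a character $\xi:K_i\to\Z$ that is non-zero on $H$. Expand $Y$ with respect to both $\xi$ and $-\xi$. In each degree, the two coefficients have almost all coordinates equal to the corresponding coefficient of the coordinate of $Y$ in $\Q B_j$. So they are equal and polynomial. The expansion is therefore finite, and its coefficients lie in $\Q K$ by induction.

Thus $J$ is invertible over $\Q K((t))$, and likewise over $\Q K((t^{-1}))$. By Sikorav's criterion \cite{Kie}, $K$ is finitely generated, and hence free.
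\end{proof}

From now on $G'$ carries the fibration $\chi'$, and $\Sigma'$ is its graph.

\subsection{Proof of Proposition \ref{p:orb}}

Choose a normal subgroup $N_0$ so deep that each exceptional path of $\Sigma$ or $\Sigma'$ is of one of two kinds. It is \emph{inner} if its lifts lie in $\sV_N$ for all $N\le N_0$, and \emph{outer} if they lie in none. All other closed paths are inner, by Lemma \ref{l:int}. We work inside $N_0$.

\emph{Step 1: matching orbits.} For every $N\le N_0$, the inner parts of $\zeta_N$ and $\zeta_N'$ have lowest term $1$, so they are equal. Take logarithms. In each degree, the sum over inner fixed point classes $g$ of $\operatorname{ind}(g)\cdot|\operatorname{Fix}(g,N_0/N)|$ is the same for both groups. Permutation characters distinguish conjugacy classes of cyclic subgroups. So by Lemma \ref{l:sep}(1), each inner class of non-zero index in either group is conjugate in $\ov{N_0}$ to a unit power of a closed path of the other. The degrees agree, so the unit is $1$.

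For the outer parts, compare orders of vanishing at the trivial character. This gives
\[
\sum_a\epsilon_a\,|\<a\>\backslash N_0/N|=\sum_{a'}\epsilon_{a'}\,|\<a'\>\backslash N_0'/N'|,
\]
where the sums run over the primitive outer paths in the covers for $N_0$ and $N_0'$, and $\epsilon=\pm1$ according to the dimension of the cell. So in every finite quotient, the corresponding signed sums of uniform measures on cyclic subgroups agree on conjugacy classes.

Let $g$ be outer, of non-zero index. In a deep quotient, the mass of the class of $g$ on the left is a non-zero multiple of its index. By compactness, $g$ is conjugate to $a'^\tau$ for some $a'$ and $\tau\in\wh\Z$. Since $\tau$ divides the non-zero integer $\chi(g)$, it is an integer times a unit. As roots of rational elements are rational, this proves (1).

\emph{Step 2: matching a face.} Take $H,N,\eta$ as in Lemma \ref{l:face}. Consider an exponentially growing component of $\Sigma'_{N'}$. By Step 1, $\eta$ takes non-positive integer values on its interior closed paths, and hence on all its closed paths. So $\eta$ is represented there by a non-positive cochain.

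The arrows where these cochains vanish form a subgraph. Apart from finitely many primitive paths, its closed paths correspond bijectively to the cyclic positive words in the $h_i$. Choose a strongly connected component $Y$ whose closed paths have the same growth rate as these words. Let $\mathcal H$ be the closure of the image of $\pi_1Y$. Interior paths are dense in $\mathcal H$, so every element of $\mathcal H$ is conjugate into $\ov H$.

We claim that $\mathcal H$ is conjugate into $\ov H$. Add $H$ to the peripheral structure of $G$, and take a deep virtually special filling in which $H$ has finite image $Q$. Then $Q$ is malnormal \cite[\S3]{GM}. It remains malnormal in the completion, by hereditary conjugacy separability \cite{MZ}.

The image of $\mathcal H$ is finite, and is partitioned by its intersections with the conjugates of $Q$. In a finite group, the conjugates of a proper non-trivial malnormal subgroup cover more than half, but not all, of the non-trivial elements. So the partition is trivial. The claim follows by compactness, and we also see that $\ov H$ is malnormal in $\cG$.

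\emph{Step 3: discreteness.} We now have a homomorphism $\psi:\pi_1Y\to\ov H=\wh H$ that sends interior paths to conjugates of positive words. Let $Q$ be a finite quotient of $H$, and let $Y_Q\to Y$ be the induced cover. Each edge of the Cayley graph of $Q$ defines an integral class on $Y_Q$ that is non-negative on closed paths. Represent these classes equivariantly by non-negative integral cochains.

This assigns a multiset of edges to each arrow of $Y_Q$. The sizes of these multisets form a non-negative cochain on $Y$ in a fixed class, so they are bounded independently of $Q$. In the limit, we obtain an equivariant assignment of a finite set $u(y)$ of edges of the profinite Cayley graph of $H$ to each arrow $y$ of the universal cover $\widetilde Y$. By positivity, if $y$ lies on the lift of an interior closed path $\gamma$, then $u(y)$ lies on the profinite axis of $\psi(\gamma)$.

Each finite path in $\widetilde Y$ lies on two such lifts with different axes, and these axes meet in at most a finite segment. So all the sets $u(y)$ along a path lie in one abstract component of the profinite Cayley graph. They are not all empty if the path is long. This attaches a component to each vertex of $\widetilde Y$, and adjacent vertices receive the same one.

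Thus $\psi(\pi_1Y)$ is conjugate into $H$. It has finite index there, as it contains positive words at the full growth rate. So a finite-index subgroup of $H$ is integral.

\emph{Step 4: from $H$ to $H_r$.} A non-cyclic subgroup of $L$ fixes at most one frame. Indeed, it contains non-commuting commutators $a,b$, which have cyclic centralisers. Two fixed frames differ by an element of $\ov{\<a\>}$, and also by an element of $\ov{\<b\>}$. They coincide because $\<a\>\<b\>$ is closed in the fibre of the relevant conjugate of $G'$.

Hence $H$ is integral. Fixing $h_1,h_2$ and varying $h_3$, we find one frame that is fixed by $y_0^swy_0^s$ for most words $w$ of length $\ell$. By comparing words that differ in one of their first three letters, we see that it is fixed by $y_0^{b}y_iy_j^{-1}y_0^{-b}$ for $b=s,s+1,s+2$. By uniqueness it is fixed by $y_0$, and so by $L$. Finally, the roots of $y_j$ lie in the closure of its cyclic centraliser in the stabiliser of this frame, so they fix the frame too. This proves (2). \qed

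\section{Reduction to polynomial growth}\label{s:red}

\subsection{The polynomial hierarchy}

\begin{lemma}\label{l:hier}
Each maximal polynomial subgroup $P\le G$ has a finite hierarchy of fibred subgroups, independent of $G'$, with the following properties.
\begin{enumerate}
\item All groups in the hierarchy are rational.
\item Each splitting is acylindrical and satisfies the hypothesis of Lemma \ref{l:glue}.
\item Each edge group has a free abelian subgroup of finite index with a basis of rational elements.
\item Each terminal group has a non-trivial central element that is rational in it.
\end{enumerate}
The elements in (3) and (4) are also independent of $G'$.
\end{lemma}

\begin{proof}
Take a completely split train track for a cyclic cover $P_1$ of $P$. The principal orbits $t_v$ have negative index in $G$, so they are rational. Their centralisers are generated by $t_v$ and Nielsen loops, up to finite index. Let $d$ be the degree of growth.

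Suppose that $d\ge2$. The edges of degree $d$ give a splitting of $P_1$ with edge groups $\<t_v\>$ and vertex groups of smaller degree. By (T3), each non-trivial power of $t_v$ fixes exactly a star, and its centraliser fixes the centre of that star. The fibres of the non-cyclic vertex groups are the maximal free factors of degree less than $d$. The stars can be recovered from the intersections of these vertex groups and from the centralisers. So this 2-acylindrical tree is canonical, and $P$ acts on it.

If $d=1$, we use the canonical acylindrical bipartite tree of \cite[\S5.2]{AM} and \cite{DT}. Its stabilisers in $P_1$ are the non-abelian centralisers $F_v\times\<t_v\>$ and the maximal copies of $\Z^2$ in which they meet. Each edge group is the intersection of the centralisers of two independent elements $t_v,t_w$.

Repeat on the vertex groups. A terminal group is commensurable with some $C(t_v)$ or $C(t_v)\cap C(t_w)$. Such a group is rational, and the frames defining it form a single orbit; in the second case, apply Lemma \ref{l:sep} first to $t_v$, and then to $t_w$ inside $C(t_v)$. So the terminal groups are rational, and (1)--(3) follow from Lemma \ref{l:glue} by induction.

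For (4), use $t_v$ if the group is abelian. Otherwise the centre is cyclic and is dense in the centre of the completion. This is clear for the Klein bottle group, and is proved in \cite{BP} in the other cases.
\end{proof}

The group $P'$ is assembled along infinite subgroups from groups with infinite centre, so it is parabolic in $G'$. By symmetry and Lemma \ref{l:sep}(2), the correspondence $P\leftrightarrow P'$ is a bijection between the conjugacy classes of maximal polynomial subgroups.

\subsection{Proof of Theorem \ref{B}}

Let $\mathcal P$ consist of the maximal polynomial subgroups of $G$, together with the maximal cyclic subgroups containing the loxodromic orbits of periodic vertices. All of these are rational, by (T2) and Proposition \ref{p:orb}. By Lemma \ref{l:sep}, the corresponding cyclic subgroups of $G'$ are maximal, loxodromic and pairwise non-conjugate. So $(G,\mathcal P)$ and $(G',\mathcal P')$ are relatively hyperbolic.

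Let $G'^+$ be the abstract amalgam of $G'$ with the groups $\ov{P'}$, one for each conjugacy class in $\mathcal P'$. Define $G^+$ likewise.

\begin{lemma}\label{l:plus}
The map $G'^+\to\cG$ is injective. Let $P\in\mathcal P$ satisfy $\ov P=x\ov{P'}x^{-1}$. Then $xG'^+$ is the only coset of $G'^+$ fixed by a given rational element of $P$.
\end{lemma}

\begin{proof}
Each element $u\in G'^+$ lies in the amalgam of $G'$ with finitely generated subgroups of the $\ov{P'}$, and this amalgam is hyperbolic relative to those subgroups. Filling them along open subgroups gives the residually finite fillings of $G'$ from \S\ref{ss:fill}, with finite peripheral groups. By \cite{Os}, if $u\ne1$ then $u$ survives in deep fillings, and if $u$ is loxodromic then it retains infinite order.

This proves injectivity. It also shows that an element of $G'^+$ which is conjugate in $\cG$ into $\ov{P'}$ is parabolic in $G'^+$. The second assertion now follows from Lemma \ref{l:sep}(2) and the malnormality of $\mathcal P'$.
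\end{proof}

We claim that $G$ fixes a coset of $G'^+$. In the universal cover of the mapping torus, each vertex $v$ of a fibre flows into the lift of a periodic vertex orbit. Let $D(v)$ be the coset fixed by the stabiliser of this lift. We show, by induction on strata, that $D$ takes the same value at the two ends of every edge $E$.

This is clear if $E$ is fixed or lies in a zero stratum. Suppose that $f(E)=Eu$, and let $v,w$ be the initial and terminal vertices. The generator $t_v$ carries $w$ to a vertex that is joined to the flow line of $w$ by the lower path $u$. So $t_v$ fixes $D(w)$, and $D(w)=D(v)$.

Suppose that $E$ grows exponentially. The frame fixed by $H_r$ assigns a coset to each lift of $\Sigma_r$. Each end of $E$ flows to a periodic direction, which is a closed path in $\Sigma_r$. So both ends receive the coset of the lift containing $E$.

Thus $D$ is constant, and its value is the coset attached to every $P\in\mathcal P$. This proves the claim, and after conjugating we have $G\le G'^+$.

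Now take the JSJ tree of cylinders of $G$ over parabolic subgroups, relative to $\mathcal P$, with every $P\in\mathcal P$ included as a vertex group \cite{GL}. It is independent of $G'$. Its edge groups are finitely generated, and its other vertex groups $V$ are elliptic in every splitting over parabolic subgroups relative to $\mathcal P$. Each edge group contains an element of non-zero degree, because $F$ is finitely generated and normal.

Consider the action of $G$ on the Bass--Serre tree of $G'^+$. The edge stabilisers in its minimal subtree likewise contain elements of non-zero degree, so they are parabolic by Lemma \ref{l:sep}(2). Hence each $V$ fixes a frame. This frame is adjacent in the tree to each neighbour $P$ of $V$, and so it defines $P$.

We can therefore replace each $P$ by $P'$ in the graph of groups, changing the edge maps only by conjugations in $\ov P$. The resulting group $G_0$ embeds in $G^+\le\cG$, as a dense subgroup of a conjugate of $G'$. Its Euler characteristic is that of $G$, namely zero. By the structure theorem of Feighn and Handel \cite{FH1}, a finitely generated subgroup of $G'$ that has Euler characteristic zero and is not in the fibre is fibred. So $G_0$ is closed, and $G_0\cong G'$. \qed

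\section{Rational subgroups of free groups}\label{s:free}

Let $F,F'$ be finitely generated free groups with the same completion. Let $T,T'$ be Cayley trees, with completions $\wh T,\wh T'$. Frames are the components of $\wh T'$ as an abstract graph.

A \emph{subtree} of $\wh T'$ is a closed subgraph that is connected in the profinite sense. Finitely many pairwise intersecting subtrees meet in a subtree (Helly's property). Any two points $p,q$ bound a unique profinite $\F_2$-chain $[p,q]$, and each non-trivial subgroup $H$ has a unique minimal invariant subtree $\wh T'_H$.

\subsection{Regions and supports}

\begin{lemma}\label{l:rat}
A non-trivial finitely generated $H\le F$ is rational if and only if $\ov H$ preserves a subtree with finite quotient. In that case $H$ is defined exactly over the frames that meet $\wh T'_H$, and these form one $\ov H$-orbit.

If $H_1,H_2$ are rational, then $\wh T'_{H_1}\cap\wh T'_{H_2}$ is finite modulo $\ov{H_1\cap H_2}$, and $H_1\cap H_2$ is rational. If $H_1\cap H_2\ne1$, then $H_1$ and $H_2$ are defined over a common frame.
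\end{lemma}

\begin{proof}
Lift a maximal tree of the finite quotient to a frame. The edge-pairing elements fix that frame and topologically generate $\ov H$. The converse is clear. For the second part, the quotient of the intersection by $\ov{H_1}\cap\ov{H_2}=\ov{H_1\cap H_2}$ embeds in the product of the two finite quotients.
\end{proof}

Fix finitely many conjugacy classes of rational maximal cyclic subgroups of $F$. We call their minimal subtrees \emph{lines}. Distinct $\wh F$-translates of lines meet in segments of bounded length.

Join each line to the frames that it meets. The resulting graph is a forest. Indeed, a chain along a line between different frames has infinite support, so the other parts of a circuit could not cancel it. The components of this forest are called \emph{regions}.

A \emph{support} for a finitely generated $C\le F$ is a subtree that is a union of finitely many $\ov C$-orbits of edges and lines. Rational subgroups have supports without lines. A subgroup that preserves a region has a support through any given point of that region, obtained by joining the point to its images under the generators.

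\begin{lemma}\label{l:one}
Let $C\le F$ be finitely generated and freely indecomposable relative to non-trivial subgroups $E_1,\dots,E_k$ that have supports $Y_j$. Then $Y=\bigcup_j\ov CY_j$ is a support for $C$. If the $E_j$ are rational, then so is $C$, and $C'$ is freely indecomposable relative to the $E_j'$.
\end{lemma}

\begin{proof}
We first note that $R=\F_2[[\wh C]]$ is flat over $\F_2C$; compare \cite{GJ}. A finitely presented module can be presented by a finite-dimensional space, together with a partial linear injection for each generator of $C$. Extend these injections to automorphisms. The presentation is then the restriction, to a direct summand, of the standard resolution of a finite module. So it remains injective after completion.

Let $I$ be the kernel of the augmentation $\bigoplus_j\F_2[C/E_j]\to\F_2$. By the relative form of Stallings's theorem, $\operatorname{Hom}(I,\F_2C)=0$. Hence $\operatorname{Hom}(I,R)=0$.

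Choose points $p_j\in Y_j$, and send $cE_i+dE_j$ to the part of $[cp_i,dp_j]$ outside $Y$. This is a homomorphism from $I$ to an inverse limit of free $R$-modules, so it vanishes. Therefore $Y$ is connected. For the last assertion, note that the corresponding module for $C'$ has the same completion as $I$.
\end{proof}

\begin{lemma}\label{l:thin}
If $C_1,\dots,C_k$ have supports $Y_i$ and $\bigcap C_i=1$, then $\bigcap Y_i$ lies in a single region.
\end{lemma}

\begin{proof}
Let $C_i(n)$ be generated by $C_i$ and the $n!$-th powers of the generators of the finitely many lines that define $Y_i$. Put $Y_i(n)=\ov{C_i(n)}Y_i$. The quotient of $Y_i(n)$ is a finite graph of bounded rank, and is the union of boundedly many edges and images of lines. So all but boundedly many of its vertices have a large neighbourhood that is just a segment of a line.

The quotient of $\bigcap_iY_i(n)$ by $\bigcap_i\ov{C_i(n)}$ embeds in the product of these graphs. Hence any embedded path in it consists of boundedly many edges and segments of translates of lines. Let $n\to\infty$. By compactness, any two points of $\bigcap Y_i$ are joined by finitely many edges and $\wh F$-translates $\ell$ of lines, where each $\ell$ lies in every $Y_i(n)$.

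It remains to show that each $\ell$ is an $F$-translate of a line. Its stabiliser is virtually contained in $\ov{C_i(n)}$, by Lemma \ref{l:rat}. Consider the axis of this stabiliser in the other tree $\wh T$. For large $n$, the Stallings graph of $C_i(n)$ is a fixed finite graph with long arcs attached, each of which closes up a line. Letting $n\to\infty$, we see that the axis meets $\ov{C_i}Z_i$, where $Z_i\subset T$ is a fixed large ball.

By Helly's property, the axis meets $\bigcap\ov{C_i}Z_i$. This is a finite subtree containing the base vertex, so it lies in $T$.
\end{proof}

\subsection{Cuts}

Let $V$ be a free group with a \emph{pattern}, that is, finitely many orbits of axes in its Cayley tree. Assume that the pattern is \emph{rigid}: $V$ has no free or cyclic splitting relative to it, and it is not the boundary of a pair of pants. A \emph{cut} is a continuous function $f:\partial V\to\F_2$. It \emph{crosses} an axis if it separates its endpoints.

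The space obtained from $\partial V$ by identifying the endpoints of each axis is a Peano continuum without cut points or cut pairs \cite{CM}. Its only local cut points are the axes, which have valence two \cite[\S4]{HH}. Thus:
\begin{itemize}
\item[(C1)] a non-constant cut crosses at least three axes;
\item[(C2)] a continuous function $\partial V\setminus\{\theta\}\to\F_2$ that crosses finitely many axes extends to a cut.
\end{itemize}

\begin{lemma}\label{l:cut}
\begin{enumerate}
\item For every sufficiently deep finite-index $N\le V$, the pattern remains freely indecomposable in $N$ after any one $N$-orbit of axes is deleted.
\item Let $\mathcal X\subset V\setminus\{1\}$ be finite, and let $\xi\in\partial V$ be fixed by no element of $\mathcal X$. There are arbitrarily deep finite-index subgroups $N$, each with a free factor $C$, such that $C$ contains a non-trivial power of every element of $\mathcal X$, is freely indecomposable relative to some of the axes that it carries, and has $\xi\notin\partial C$.
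\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is Wilton's local theorem \cite{W1}.

For (2), let $S$ be the set of axes through an edge $e$. We first show that a cut which crosses at most one axis outside $S$ is constant on each complementary component of a ball $B(e,R_0)$, with $R_0$ independent of $e$.

If not, take a sequence of counterexamples rooted at $e$. Translate a deepest vertex below which the cut is non-constant to the base vertex, and pass to a limit. The roots converge to an end $\theta$, and we obtain a non-constant continuous function on $\partial V\setminus\{\theta\}$ that crosses at most one axis. By (C2), it extends to a cut crossing at most two axes, contradicting (C1).

Enlarge $S$ by the finitely many axes crossed by such cuts. Now no cut crosses exactly one axis outside $S$, and every cut crossing only $S$ is supported in $B(e,R_0)$.

Choose $e$ far along the ray from the convex hull of the axes of $\mathcal X$ to $\xi$. Given $R$, close up the axes in $S$ and those of $\mathcal X$ by high powers, and apply M.~Hall's theorem. This gives a subgroup $N$ such that $N\cdot B(e,R_0)$ misses the hull, and such that the axes of $N\cdot S$ meeting any ball of radius $R$ lie in a single translate of $S$.

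For large $R$, every cut crossing only $N\cdot S$ is a sum of $N$-translates of cuts crossing only $S$. If not, take counterexamples with the smallest supporting subtrees, root them at an end, and pass to a limit as before. The limit extends to a non-constant cut, which crosses at most one axis outside a translate of $S$, and hence none. Adding this cut to a late term of the sequence reduces its supporting subtree, a contradiction.

So, after $N\cdot S$ is deleted, no free splitting of $N$ relative to the remaining axes separates the endpoints of the elements of $\mathcal X$. Let $C$ be the relative Grushko factor that carries them. The cut defined by $e$ crosses no remaining axis, so it is constant on $\partial C$. Thus $\xi\notin\partial C$.
\end{proof}

\subsection{The decomposition}

Now let $\La,\La'$ be virtually free groups with the same completion. Define lines and regions using corresponding free normal subgroups $F,F'$ of finite index and a $\La$-invariant set of lines. The frames for $\La'$ and for $F'$ are the same, and an infinite subgroup is rational if its intersection with $F$ is.

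A \emph{surface vertex} of a splitting is a non-elementary vertex group that is virtually the fundamental group of a compact surface, with the infinite incident edge groups as its boundary groups.

\begin{proposition}\label{p:dec}
Let $K_1,\dots,K_m\le\La$ be infinite rational subgroups, and let $K_i$ preserve a region $D_i$. There is a splitting of $\La$ over finite and two-ended groups, depending only on $\La$ and the $K_i$, with the following properties.
\begin{enumerate}
\item Each vertex group is finite, a surface vertex, or an infinite group that we call \emph{solid}. Each $K_i$ lies in a solid vertex group.
\item The infinite local groups are rational, and they correspond to those of the analogous splitting of $\La'$ for the $K_i'$.
\item After adding finitely many lines, each of which is integral or determined by $\La$ and the $K_i$, every solid group $W$ preserves a region that contains $D_i$ whenever $K_i\le W$.
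\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: a malnormal family.} Suppose that two distinct conjugates of the $K_i$, counted by cosets, have infinite intersection. Let $I$ be its intersection with $F$. Then $I$ is rational and preserves both regions. The minimal subtree of each non-trivial subgroup of $I$ meets both regions, because it lies in supports constructed inside them.

The group $I$ contains a non-trivial element that fixes a frame or a line. Indeed, if $g\in I$ moves the frame of a point $p\in\wh T'_I$ of the first region, then $[p,gp]$ has infinite overlap with a line, and Lemma \ref{l:rat} applies. Adding the line of this element merges the two regions. The group generated by the two conjugates, or by one of them and the conjugating element, preserves the merged region. It is rational by Lemma \ref{l:rat}.

Each such move reduces the number of orbits of edges in the minimal subtrees in a fixed proper $\La$-tree. So we reach the smallest almost malnormal family $\mathcal K$ containing the $K_i$. By Lemma \ref{l:rat}, it corresponds to the analogous family in $\La'$.

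Take a Stallings--Dunwoody decomposition relative to $\mathcal K$. By Lemma \ref{l:one}, applied in both directions, its infinite vertex groups $B$ correspond to those of $\La'$. In each $B$, take the JSJ tree of cylinders over elementary subgroups relative to $\mathcal K$, with all members of $\mathcal K$ included as vertices \cite{GL,HH}. This tree is unchanged on passing to finite index, so we may assume that $B$ is free.

The tree is bipartite. On one side are the members of $\mathcal K$ and other cyclic groups. On the other side are the surface vertices, including pairs of pants, and the rigid vertices. A cyclic vertex of valence two outside $\mathcal K$ has a rigid neighbour, and we treat it as part of an edge.

The solid groups are the stabilisers of the components that remain when the surface vertices are deleted. If we also delete all cyclic edges, we call the remaining components \emph{blocks}.

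Give each rigid vertex $V$ a rigid pattern, consisting of its cyclic edge groups and finitely many elements in each non-cyclic edge group. By Serre's lemma, generators and their pairwise products suffice, with one more element to exclude pairs of pants.

\emph{Step 2: pruning.} Take a finite cover of the graph of groups in which Lemma \ref{l:cut}(1) holds at every rigid vertex, each cyclic vertex outside $\mathcal K$ has its full valence, and the underlying graph has large girth.

Delete a cyclic edge leaving a chosen block. If its other end is a surface vertex, delete that vertex and all its edges too. By the girth condition, each remaining vertex loses at most one edge. So each remaining vertex outside $\mathcal K$ is still freely indecomposable relative to its edges, and those that are cyclic keep at least two edges.

A graph of groups with cyclic edge groups and these properties is freely indecomposable \cite[Theorem 18]{W1}. To apply this relative to $\mathcal K$, first amalgamate each member $K$ with $K\times\Z$. So the component containing the chosen block is freely indecomposable relative to $\mathcal K$. By Lemma \ref{l:one}, it is rational.

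The stabiliser of a block is commensurable with an intersection of finitely many such groups. Hence it is rational, and so are the edge groups between blocks.

\emph{Step 3: surface vertices.} Let $Q$ be a surface vertex, with boundary elements $c_j$ lying in block stabilisers $W_j$. Their fundamental cycles sum to zero modulo $2$ in $\ov Q\backslash\wh T'$.

An edge that lies on the axis of $c_0$ and on another boundary axis lies in $\wh T'_{W_0}$ and in the subtree of another neighbour of $Q$ in the profinite Bass--Serre tree. Modulo $\ov{W_0}$, there are only finitely many pairs consisting of an edge of $\wh T'_{W_0}$ and a translate of a block whose subtree contains it. An element of $\ov{W_0}$ that carries one of these neighbours of $Q$ to another fixes $Q$, so it lies in $\ov{\<c_0\>}$.

Thus the cycle of $c_0$ can cancel along only finitely many edges, so it has finite support. It therefore contains a finite circuit, and $c_0$ is rational. By Lemma \ref{l:one}, so is $Q$.

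The double of $Q'$ along the $c_j'$ is a limit group with the completion of a closed surface group, so it is that surface group \cite{W2}. Hence $Q'$ is a surface group with boundary elements $c_j'$.

By Lemma \ref{l:glue}, the solid groups are rational and $B'$ has a corresponding splitting. Each $Q'$ lies in a surface vertex of the JSJ decomposition of $B'$. By symmetry, the surface vertices correspond exactly. This proves (2).

\emph{Step 4: rigid vertices preserve regions.} Let $V$ be rigid, and let $\mathcal X\subset V$ be a finite set of at least three pairwise non-commuting elements. For $\xi\in\partial V$, apply Lemma \ref{l:cut}(2) to the elements of $\mathcal X$ that do not fix $\xi$.

In a cover as in Step 2, replace one lift of $V$ by the resulting free factor. Delete its non-cyclic edges and the cyclic edges that it no longer carries, and prune as before. We obtain a group $C_\xi$ that is freely indecomposable relative to subgroups of members of $\mathcal K$. These subgroups preserve regions, so $C_\xi$ has a support by Lemma \ref{l:one}.

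By compactness, there are finitely many $\xi$ such that the groups $C_\xi\cap V$ have no common limit point. Each edge at $V$ is then omitted by one of the $C_\xi$, so these groups have trivial intersection. Any two of them share a power of an element of $\mathcal X$. By Helly's property and Lemma \ref{l:thin}, their supports meet in a non-empty subset of a single region $D_V$.

If $\mathcal X\subset\mathcal X_1$, then the supports for both sets together still intersect pairwise, so they determine the same region. Thus $D_V$ is independent of all choices, and is $V$-invariant.

Let $E=V\cap K$ be a non-cyclic edge group. Take $\mathcal X=\{a,b,c\}$ to be a free basis of a subgroup of $E$. The groups $\<a,b\>$, $\<b,c\>$ and $\<c,a\>$ have supports through a common point of the region of $K$. These supports meet those of all the $C_\xi$. So $D_V$ is the region of $K$.

Finally, add the lines of all the cyclic edge groups. As in Step 1, a region preserved by such a group now contains its line. So all the vertices inside a solid group have the same region, proving (3).
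\end{proof}

\section{Finiteness}\label{s:fin}

\subsection{Diagrams}

A \emph{diagram} in a group $\G$ is a finite directed graph with three kinds of edges:
\begin{itemize}
\item \emph{plain edges} $i\to j$, labelled by elements $g\in\G$;
\item \emph{loops} at $i$, labelled by elements $c\in\G$ of infinite order;
\item \emph{links} $i\to j$, each attached to a loop $c$ that occurs at both $i$ and $j$.
\end{itemize}
A \emph{realisation} consists of a subgroup $\G'\le\wh\G$ with $\wh{\G'}=\wh\G$, elements $x_i\in\wh\G$, labels $g',c'\in\G'$, and exponents $\lambda\in\wh\Z^\times$ and $\tau\in\wh\Z$, such that respectively
\[
x_i^{-1}gx_j=g',\qquad x_i^{-1}cx_i=c'^{\lambda},\qquad x_i^{-1}x_j=c'^{\tau}.
\]
Given two realisations, put $z_i=x_i'^{-1}x_i''$, $\mu=\lambda''/\lambda'$ and $\rho=\tau''-\mu\tau'$. Then
\[
z_i^{-1}g'z_j=g'',\qquad z_i^{-1}c'z_i=c''^{\mu},\qquad z_i^{-1}z_j=c''^{\rho}.
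\]
Given an integer $\sigma$ for each link, a \emph{$\sigma$-isomorphism} is an isomorphism $\Psi:\G'\to\G''$ together with elements $y_i\in\G''$ such that
\[
y_i^{-1}\Psi(g')y_j=g'',\qquad y_i^{-1}\Psi(c')y_i=c'',\qquad y_i^{-1}y_j=c''^{\sigma}.
\]

Consider numbers $\rho_e\in\wh\Z$, each with an associated unit $\mu_e$. An \emph{$n$-specialisation} is a family of integers $\sigma_e\equiv\rho_e \pmod{n!}$ with the following property. For each $\mu$, and for all integers $a_e,b,b'$ with $|a_e|\le n$,
\[
\sum_{\mu_e=\mu}a_e\rho_e=b+b'\mu\quad\Longrightarrow\quad\sum_{\mu_e=\mu}a_e\sigma_e=b+b'.
\]

\begin{lemma}\label{l:spec}
Given $n$ and $k$, there is an $n_1$ with the following property. For a family of at most $k$ numbers with all $\mu_e\equiv1\pmod{n_1!}$, every $n_1$-specialisation of a subfamily extends to an $n$-specialisation of the whole family. In particular, $n$-specialisations exist.
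\end{lemma}

\begin{proof}
Treat each $\mu$ separately. Write the relations with coefficients at most $n$ as $M_1\rho^1+M_2\rho^2=b+b'\mu$, where $\rho^1$ is the subfamily. There are finitely many possible matrices. Choose an integer vector $r\equiv\rho^2\pmod{n_1!}$, and put $d=b+b'-M_1\sigma^1-M_2r$.

The vector $d$ is divisible by $n_1!$. It is annihilated by the left kernel of $M_2$, because $\sigma^1$ is an $n_1$-specialisation. So for large $n_1$ we have $d=n!\,M_2w$ with $w$ integral, and we take $\sigma^2=r+n!\,w$. The empty family is a specialisation, since each $\mu$ is $1$ or irrational.
\end{proof}

Call a family of realisations \emph{bounded} if there is an $n$, and a partition of the family into finitely many classes, such that any two realisations in one class are $\sigma$-isomorphic for every $n$-specialisation $\sigma$ of $\rho$.

We may always refine the partition so that every $\mu$ is congruent to $1$ modulo a prescribed integer. By Lemma \ref{l:spec}, a bounded family therefore contains finitely many isomorphism types. The lemma also allows us to adjoin boundedly many auxiliary numbers to $\rho$, and to assume that these are specialised too. We do both without further comment.

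\subsection{Virtually free groups}

\begin{proposition}\label{p:vf}
The virtually free realisations of any diagram in a finitely generated virtually free group $\La$ form a bounded family. For a prescribed open normal subgroup $N\le\wh\La$, we may also require that $\Psi(g)\equiv g$ and $y_i\equiv z_i$ modulo $N$.
\end{proposition}

\begin{proof}
There are finitely many conjugacy classes of finite subgroups in $\wh\La$. So two embeddings of a finite group that agree modulo a sufficiently small open subgroup are conjugate by an element of $N$. If both embeddings land in $\La''$, this element can be taken in $\La''$ \cite{CZ,RZ}. We call this the \emph{perturbation principle}. We allow for its two uses below by shrinking $N$ at the outset.

Take the lines of the loops. In each component of the diagram, translate the frames along a maximal tree so that adjacent ones are equal or linked. The labels of loops and cycles then generate a rational subgroup $K$, which preserves the region containing these frames. If $K$ is finite, the perturbation principle will supply the $y_i$ once $\Psi$ is constructed. Apply Proposition \ref{p:dec} to the infinite groups $K$.

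\emph{Step 1: the partition.} The corresponding splittings of the groups $\La'$ have bounded size once reduced, since all $\La'$ contain a free subgroup of the same index and rank. By Nielsen realisation, there are finitely many possibilities for their surface vertices. So there are finitely many possibilities for the following data:
\begin{itemize}
\item the graph, the edge groups and the non-solid vertex groups;
\item the stabilisers $U'$, in the solid groups, of the lines determined by $\La$ and the diagram;
\item the inclusions among these groups;
\item the residues, modulo a very small open subgroup, of these groups, the stable letters, the labels, the $x_i$, and the elements conjugating $\ov W$ to $\ov{W'}$ and $\ov U$ to $\ov{U'}$.
\end{itemize}
Partition the realisations according to these data, and take two in one class. All the groups listed are matched by isomorphisms that are congruent to the identity.

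\emph{Step 2: solid vertices.} Apply Proposition \ref{p:dec} to the pair $\La',\La''$. Each solid group $W'$ preserves a region that contains the relevant frames $z_i$. Restrict to the subtree $D$ of this region formed by the frames that define $W'$ and the lines that have infinite stabiliser in $W'$. Each frame in $D$ is a right $\La''$-torsor. We shall identify all of these torsors with each other.

Consider a line in $D$, with stabiliser $U'$. After conjugation we have $\ov{U'}=\ov{U''}$. There is an isomorphism $\beta_0:U'\to U''$ that is congruent to the identity. For the lines listed above, this comes from Step 1. For an integral line we may arrange that $U'=U''$, because $\wh\Z/\Z$ is uniquely divisible.

Let $\<u\>$ be a deep normal cyclic subgroup of $U''$, and write $g=\beta_0(g)u^{\kappa(g)}$ for $g\in U'$. On elements centralising $u$, the function $\kappa$ is $\mu-1$ times the translation number. It is determined by this and by its value $\kappa_1$ on one element inverting $u$, if there is one.

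We want an isomorphism $\beta_U(g)=\beta_0(g)u^{\kappa_0(g)}$, and a map
\[
s:\ov{U''}\to U'',\qquad s(u^\tau\gamma)=u^{\tau_0}\gamma,
\]
that is congruent to the identity and satisfies $s(g\omega\gamma)=\beta_U(g)s(\omega)\gamma$ for $g\in U'$ and $\gamma\in U''$. We also want $s$ to send each link to its prescribed power $c''^\sigma$.

The links, and the coincidences between $(U',U'')$-double cosets of their endpoints, impose boundedly many linear equations on $\kappa_1$ and the exponents $\tau$ of the endpoints. These equations have bounded coefficients and constants in $\Z+\mu\Z$. So a specialisation supplies $\kappa_0$ and the values of $s$ on these double cosets, with $\mu$ replaced by $1$.

On any other double coset, the only constraint comes from an element that inverts $u$ and fixes the frame. It has the form $2\tau_0\pm\kappa_0=b$, where $2\tau\pm\kappa=b\in\Z$, and is soluble because $\kappa_0\equiv\kappa$.

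Make these choices equivariantly. Each map $s$ identifies the frames along its line. Since $D$ is a tree, all its frames are identified with one torsor. The action of $W'$ on this torsor gives a homomorphism $\beta:W'\to\La''$, and the images of the $z_i$ give elements $y_i$ with the required equations and congruences. Apply Lemma \ref{l:glue} to a cocompact subtree of $D$. This gives a splitting of $W''$, and $\beta$ is an isomorphism of graphs of groups. So $\beta$ is an isomorphism onto $W''$.

\emph{Step 3: assembly.} On each two-ended edge group, $\beta$ agrees with the isomorphism of Step 1 up to conjugation in $W''\cap N$, because $\beta_U$ is a conjugate of $\beta_0$. The same holds on finite edge groups, by the perturbation principle. So the local isomorphisms assemble to give $\Psi$.
\end{proof}

\subsection{Groups with centre}

\begin{proposition}\label{p:centre}
Let $S$ be free-by-cyclic. Consider a diagram in $S$ with a loop labelled by a central element $t$. Its free-by-cyclic realisations in which $t'$ has non-zero degree form a bounded family.
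\end{proposition}

\begin{proof}
As in \cite{BP}, we pass to the virtually free quotient $\La=S/\<t\>$. Loops with finite image, and their links, become plain edges. Fix a highly divisible integer $m$. Proposition \ref{p:vf} gives $\sigma$-isomorphisms $\beta:\La'\to\La''$ that lift to $\sigma$-isomorphisms $S'/\<t'^m\>\to S''/\<t''^m\>$, because both extensions are pulled back from one finite quotient.

The group $H^2(\La';\Z)$ has bounded exponent, so $\beta$ also lifts to an isomorphism $\Psi_0:S'\to S''$ with $\Psi_0(t')=t''$. Each required equation then fails by a power of $t''$. These defects form an integral $1$-cochain $d$ on the diagram.

Changing $\Psi_0$ and the $y_i$ changes $d$ by an arbitrary element of the group $\mathsf L$ generated by $\operatorname{Hom}(\La',\Z)$ and the coboundaries. The torsion in the quotient by $\mathsf L$ is determined by the original diagram. Modulo $m$, the cochain $d$ comes from $\operatorname{Hom}(\La',\Z/m)$ and a coboundary. So, for suitable $m$, it suffices to prove that $d\in\Q\mathsf L$.

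Since $t$ is a loop, this amounts to the following assertion about rational homology. If $(k_e)$ is a cycle in the diagram with
\[
\sum_{\rm plain}k_eg'_e+\sum_{\rm loops}k_ec'_e=0,
\]
then
\[
w:=\sum_{\rm plain}k_eg''_e+\sum_{\rm loops}k_ec''_e+\sum_{\rm links}k_e\sigma_ec''_e=0 .
\]
What we know is that, over $\wh\Z\otimes\Q$,
\begin{equation}\label{e:hom}
\sum_{\rm plain}k_eg''_e+\sum_{\rm loops}k_e\mu_ec''_e+\sum_{\rm links}k_e\rho_ec''_e=0.
\end{equation}

The minimal linear relations among the classes of the loops correspond in $S$, $S'$ and $S''$. The ratio of any two exponents in such a relation is therefore a rational unit, and so is $\pm1$. It follows that these relations are the same up to signs, and that the spans of the $c''$ for different values of $\mu$ are independent.

The cycles in question are spanned by cycles with bounded coefficients on the plain edges and links, and with bounded denominators on the loops. This is because the condition on the plain edges, namely that their sum lies in the span of the loops, can be read in $S$.

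Choose a basis of this span consisting of loops, and take a coordinate of \eqref{e:hom}. After clearing a bounded denominator, we obtain a relation $\sum a_e\rho_e=b+b'\mu$ that has bounded coefficients and involves a single $\mu$. Its specialisation says that the corresponding coordinate of $w$ vanishes.
\end{proof}

\subsection{Descending the hierarchy}

Let $A$ be a group in a hierarchy from Lemma \ref{l:hier}. We consider the realisations whose groups $A'$ arise from free-by-cyclic groups $G'$ as in Section \ref{s:red}. We assume that each vertex of the diagram is joined by plain edges to a loop whose label $c'$ has non-zero degree.

\begin{proposition}\label{p:poly}
These realisations form a bounded family.
\end{proposition}

\begin{proof}
For terminal groups this is Proposition \ref{p:centre}. Otherwise, $A$ and $A'$ act on trees $T,T'\subset\wh T$, and we may assume the result for the vertex groups.

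\emph{Step 1: anchoring the frames.} We arrange that each $x_iT'$ contains a vertex of $T$ that is independent of the realisation. Consider a component of the diagram with its links removed.

Suppose that it has an elliptic loop $c$. By acylindricity, $C(c)$ fixes a vertex $v(c)\in T$. By Lemma \ref{l:sep}, $v(c)$ lies in $xT'$ for every frame $x$ defining $c$.

A hyperbolic loop $c$ has $\lambda=\pm1$, because $c$ and $c'$ translate their profinite axes by integers. So if all loops in the component are hyperbolic, then the group generated by its loops and cycles fixes the frame $x$. If this group is not cyclic, it contains two elements with distinct axes. Their profinite axes meet in at most a finite segment, so the bridge or overlap between them lies in both $T$ and $xT'$.

If the group is cyclic, we can move $x$ along the profinite axis, by an exponent $\theta\in\wh\Z$, so that $xT'$ contains the axis in $T$. After this, all links along hyperbolic loops have integer exponents. We regard these links and loops as plain edges. The original links are recovered by specialising the exponents $\theta$.

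\emph{Step 2: restricting to vertex groups.} Choose finite subtrees $T_i\subset T\cap x_iT'$, independent of the realisation. Take them large enough that $T_i$ contains $v(c)$ for each elliptic loop $c$ at $i$, and that $T_i$ meets $gT_j$ for each plain edge.

For a vertex or edge $w$ of $T_i$, take $\gamma\in A$ and $\gamma'\in A'$ that carry the chosen orbit representatives to $w$ and to $x_i^{-1}w$. After the conjugations in Lemma \ref{l:glue}, $\gamma^{-1}x_i\gamma'$ is an element of the completed local group. These elements are the vertices of diagrams in the local groups. The incidences in $T_i$, and the identifications made by plain edges, give plain edges. Each loop $c$ and its links are placed at $v(c)$.

Let $C$ be an edge group, with the rational basis $c_1,\dots,c_s$ from Lemma \ref{l:hier}(3). Every element of $\ov C$ has the form $c_1'^{\tau_1}\cdots c_s'^{\tau_s}\gamma'$ with $\gamma'\in C'$. So we can join each vertex of the diagram in $C$ to a base vertex by $s$ links and a plain edge. We express a fixed generating set of $C$ in the same way. Insert this enlarged diagram into the diagrams of both adjacent vertex groups.

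\emph{Step 3: assembly.} Apply the inductive hypothesis to the vertex diagrams, with a common specialisation of all their links. The restriction of a $\sigma$-isomorphism to $C'$ is determined by $\sigma$, because the diagram prescribes it on generators. So the isomorphisms of adjacent vertex groups agree on $C'$, and they assemble to give $\Psi:A'\to A''$.

For each $i$, the elements attached to the simplices of $T_i$ determine a single $y_i\in A''$, by the plain edges recording the incidences. The remaining edges give the required equations.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{C}]
Take a diagram with a vertex for each tuple and a loop for each of its entries, and apply Proposition \ref{p:vf}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Theorem \ref{B} and its proof, $G'$ is determined by the groups $P'$ together with the conjugacy classes of the embeddings $E\to P'$ of the incident edge groups. Each such embedding is conjugate in $\ov P$ to the inclusion $E\to P$.

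Form a diagram in $P$ with a vertex for each $E$. At this vertex, place a plain edge for each generator of $E$, and a loop labelled by an element of $E$ of non-zero degree. This element is integral, so it also has non-zero degree in $G'$.

Every $G'$ gives a realisation of this diagram, and there are no links. By Proposition \ref{p:poly}, or by Proposition \ref{p:centre} if $P$ is cyclic, there are finitely many possibilities for $P'$ and its edge embeddings, up to isomorphism. Hence there are finitely many possibilities for $G'$.
\end{proof}

\end{document}
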